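# Unstable Torsion

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The stable parametrized $h$-cobordism theorem of Waldhausen [30, 31] describes the concordances of a compact smooth manifold $M$ after $M$ has been multiplied by a cube of arbitrarily large dimension. Let $\mathcal C(M)$ be the group of diffeomorphisms of $M\times I$ which fix $M\times0\cup\partial M\times I$. Its classifying space $\mathcal H(M)$ classifies bundles of trivial $h$-cobordisms on $M$. With $\mathcal H^s(M)=\operatorname{hocolim}_r\mathcal H(M\times I^r)$, the theorem gives
$$\pi_j\mathcal H^s(M)\otimes\mathbb Q\ \cong\ \big(\pi_{j+1}A(M)\otimes\mathbb Q\big)\big/H_{j+1}(M;\mathbb Q),\qquad j\ge1. \tag{1.1}$$
The index theorem of Dwyer, Weiss, and Williams [9] interprets this isomorphism as a higher torsion. For a disk the right side is $K_{j+1}(\mathbb Z)\otimes\mathbb Q$, which has rank one for $j=4k$ and vanishes otherwise [4].

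One would like to know which values of the torsion occur on a manifold of a given dimension $d$. Earlier answers hold in a range of degrees proportional to $d$. Igusa's stable range is about $d/3$ [18]. In high dimensions the rational stable range is exactly $d-4$ for simply connected spin manifolds [16, 20], and $d-5$ for spin manifolds with infinite cyclic fundamental group [22]. The $K$-theory classes of Farrell and Hsiang [11] for odd dimensional disks were shown by Krannich and Randal-Williams [20] to exist up to degree about $3d/2$. We prove that a fixed number of stabilizations suffices in all degrees at once.

**(1.2) Theorem.** *Let $N$ be a compact simply connected smooth manifold, possibly with boundary. Then*
$$\pi_j\mathcal H(N\times I^6)\otimes\mathbb Q\longrightarrow\pi_j\mathcal H^s(N)\otimes\mathbb Q$$
*is onto for every $j\ge1$. If $N$ is rationally formal, $I^6$ may be replaced by $I^4$.*

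For disks we find the exact dimension in which the $K$-theory of the integers first appears. Let $\tau_{2k}$ denote the higher Franz–Reidemeister torsion class of degree $4k$ [19].

**(1.3) Theorem.** *For every $k\ge1$ there is a smooth $D^5$-bundle over $S^{4k}$, trivialized along the boundary, with $\tau_{2k}\neq0$. The map*
$$\pi_{4k}\mathcal H(D^d)\otimes\mathbb Q\longrightarrow K_{4k+1}(\mathbb Z)\otimes\mathbb Q$$
*is onto for $d\ge4$ and zero for $d\le3$.*

**(1.4) Corollary.** *Let $M$ be any nonempty compact smooth manifold of dimension $d\ge4$. For every $k\ge1$, the group $\pi_{4k-1}\mathcal C(M)$ has an element of infinite order. If $d$ is odd, so does $\pi_{4k-1}\mathrm{Diff}_\partial(M)$.*

For the last assertion in the stable range, see Ebert [10].

Our starting point is Becker's proposal [1] to refine the torsion of a bundle by means of a nonzero vertical vector field, as Turaev [28] did for a single manifold. We use the vector fields of circle actions without fixed points. Their torsion is carried by closed orbits, and a circle bundle can have torsion in arbitrarily high degrees. To attach such a bundle to a trivial one, we must embed it in a Euclidean space of fixed dimension. For the Hopf bundle $\eta$ over $\mathbb CP^n$, with $n$ large, the Borsuk–Ulam theorem forbids this. It becomes possible for a power of $\eta$.

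**(1.5) Theorem.** *For every $n$ and all sufficiently divisible $m$, there is a fiberwise smooth embedding $S(\eta^m)\times D^3\to\mathbb CP^n\times\mathbb R^4$.*

Here $S(\,\cdot\,)$ is the unit circle bundle, and "all sufficiently divisible $m$" means all positive multiples of some integer.

Let us indicate how (1.5) leads to the other results. We replace a tube around an embedded circle bundle in $D^5$ by a bundle of mapping tori of a map of order six. This proves (1.3). For (1.2) we let the circles run through families of loops in $N$, and compute the refined torsion by its trace in cyclic homology. The trace is given by Bernoulli numbers, so it reaches only half of the weights. The other half is reached by transfer along a second circle bundle.

Several ingredients have antecedents. Lemma (4.1) is a topological counterpart of a formula of Bunke [6]. Up to a constant factor, our disk bundle has the torsion of Hatcher's construction (see [19]) for a virtual bundle $\lambda+\lambda^6-\lambda^2-\lambda^3$. Galatius and Randal-Williams [12] used cyclic group actions to detect Pontryagin classes in low dimensions, and Bökstedt, Hsiang, and Madsen [3] used cyclotomic units in $A$-theory. Section 3 is a weight argument in the manner of Sullivan [27]. Weights of a different origin were applied to knot spaces in [2].

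We do not know whether $I^4$ suffices in (1.2) for every simply connected $N$, or whether (1.2) holds for other fundamental groups.

## 2. Lens spaces

Let $\mathbb T$ be the circle group and $\mu_a$ its subgroup of order $a$. We have $S(\eta^b)=S^{2n+1}/\mu_b$. The principal $\mu_a$-bundle $S(\eta^m)\to S(\eta^{am})$ is classified by
$$S(\eta^{am})\longrightarrow B\mu_{am}\longrightarrow B\mu_a, \tag{2.1}$$
where the second map is induced by $z\mapsto z^m$. Raising homogeneous coordinates to the $l$-th power defines a *power map* of $\mathbb CP^n$, which pulls $\eta$ back to $\eta^l$.

**(2.2) Lemma.** *Let $Z\to B\mu_a$ be a fibration with simply connected fiber. For every $n$ there is an $m$ such that (2.1) lifts to $Z$.*

*Proof.* Let $J$ be a $\mu_b$-module. We claim that inflation $H^i(\mu_b;J)\to H^i(\mu_{b^2};J)$ is zero for $i\ge3$. On the cochains of the periodic resolutions, inflation is multiplication by $b^{\lfloor i/2\rfloor}$. Let $t$ be a generator. A cocycle $x$ of odd degree has norm zero, so $bx\in(t-1)J$. A cocycle $x$ of even degree is invariant, so $b^2x$ is its norm for $\mu_{b^2}$. This proves the claim.

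A lift exists on the $2$-skeleton of $B\mu_a$. Suppose that one exists on the $i$-skeleton of $B\mu_b$, where $a\mid b$ and $i\ge2$. The next obstruction has degree $i+1\ge3$, so by the claim there is a lift on the $(i+1)$-skeleton of $B\mu_{b^2}$. Continue up to dimension $2n+1$. ∎

Let $\rho$ be the representation of $\mu_6$ on $\mathbb C^2$ in which $w$ acts by $(w^3,w^2)$.

**(2.3) Corollary.** *For every $n$ and all sufficiently divisible $m$:*

(i) *There is a smooth map $\sigma:S(\eta^m)\to S^2$ with $\sigma(-x)=-\sigma(x)$.*

(ii) *The $SO(4)$-bundle $S(\eta^m)\times_{\mu_6}\rho$ over $S(\eta^{6m})$ is trivial.*

*Proof.* For (i), apply the lemma to the Borel construction of the antipodal action on $S^2$. For (ii), the composite $\mu_{12}\to\mu_6\to SO(4)$ lifts to $\mathrm{Spin}(4)$, since the homomorphism $w\mapsto(w^6,w^4)$ on $\mathbb T$ does. Apply the lemma to the resulting principal $\mathrm{Spin}(4)$-bundle over $B\mu_{12}$. Both properties pass from $m$ to its multiples by pulling back along power maps. ∎

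## 3. Proof of theorem (1.5)

The space $\mathcal E=\mathrm{Emb}(S^1,\mathbb R^4)$ is simply connected [5, Proposition 3.9]. Its homotopy groups are finitely generated. Indeed, the tower of embedding calculus converges in codimension three [15, 33]. Its first stage is the free loop space of $S^3$. Each layer is a space of sections, over a finite CW pair, of a fibration whose fiber is the total fiber of a cube of configuration spaces of $\mathbb R^4$. These configuration spaces are simply connected and homotopy finite, so Serre's finiteness theorem applies.

Let $\mathcal E(m)\to\mathbb CP^n$ be the bundle whose fiber over $b$ is $\mathrm{Emb}(S(\eta^m)_b,\mathbb R^4)$. Identify $\mathbb R^4$ with the quaternions. If $\dot f$ is the unit tangent field of an embedded oriented circle, then $\mathbf i\dot f,\mathbf j\dot f,\mathbf k\dot f$ frame its normal bundle. It is therefore enough to find a section of $\mathcal E(m)$ for one $m>0$. Power maps then give sections for its multiples.

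*Cabling.* Choose $m$ and $\sigma$ as in (2.3)(i), and regard $S^2$ as the imaginary unit quaternions. Let $\epsilon(f)>0$ be a continuous function on $\mathcal E(2m)$ which is smaller than the radius of a tubular neighborhood of $f$. Using the squaring map $S(\eta^m)\to S(\eta^{2m})$, define
$$\phi:\mathcal E(2m)\longrightarrow\mathcal E(m),\qquad \phi(f)(x)=f(x^2)+\epsilon(f)\,\sigma(x)\,\dot f(x^2). \tag{3.1}$$
Since $\sigma$ is odd, $\phi(f)$ is an embedding. The map $\phi$ covers the identity of $\mathbb CP^n$.

*A rational section.* Let $O=\mathbb Q[c]/c^{n+1}$, and let $\mathcal M=(O\otimes\Lambda V,d)$ be the relative minimal model of $\mathcal E(m)\to\mathbb CP^n$. Thus $V^i$ is dual to $\pi_i\mathcal E\otimes\mathbb Q$, and $V^i=0$ for $i\le1$.

The bundle $\mathcal E(2m)$ is the pullback of $\mathcal E(m)$ by a power map. Its model is obtained from $\mathcal M$ by base change along the automorphism $c\mapsto2c$ of $O$. Hence (3.1) gives an endomorphism of differential graded algebras
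$$\varphi:\mathcal M\longrightarrow\mathcal M,\qquad \varphi(c)=c/2.$$

Put $\mathcal M_i=O\otimes\Lambda V^{<i}$. For $v\in V^i$ we have $dv\in\mathcal M_i$ and
$$\varphi(v)=\varphi_0(v)+\omega(v),\qquad \varphi_0(v)\in V^i,\quad \omega(v)\in\mathcal M_i.$$
Here $\varphi_0$ is dual to the endomorphism of $\pi_i\mathcal E$ induced by $\phi$ on a fiber. That group is finitely generated, so the eigenvalues of $\varphi_0$ are algebraic integers. In particular,
$$\varphi_0-2^{-j}\ \text{ is invertible for every } j\ge1. \tag{3.2}$$

We construct an $O$-algebra map $s:\mathcal M\to O$ with $sd=0$ and $s\varphi=\varphi s$. Suppose it is defined on $\mathcal M_i$. For $v\in V^i$,
$$s\,d(\varphi_0v)=s\,d(\varphi v)=s\,\varphi(dv)=\varphi(s\,dv).$$
If $i+1=2j$, this says that $sd\circ(\varphi_0-2^{-j})=0$ on $V^i$, so $sd=0$ there by (3.2). If $i+1$ is odd, the same conclusion holds because $O^{i+1}=0$. Now set $s=0$ on $V^i$ if $i$ is odd. If $i=2j$, define $s$ on $V^i$ by
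$$s\circ(\varphi_0-2^{-j})=-s\,\omega.$$
Then $s$ has the required properties on $\mathcal M_{i+1}$.

*Clearing denominators.* The map $s$ is realized by a map $\mathbb CP^n\to\mathcal E(m)_{\mathbb Q}$ which preserves $c$. The homotopy fiber of $\mathcal E(m)\to\mathcal E(m)_{\mathbb Q}$ has torsion homotopy groups. The obstructions to lifting therefore lie in groups $H^{2j}(\mathbb CP^n;J)$ with $J$ torsion and $j\geq 1$. The $l$-th power map multiplies such a class by $l^j$.

After finitely many compositions with power maps we obtain a map $\mathbb CP^n\to\mathcal E(m)$ whose projection to $\mathbb CP^n$ pulls $\eta$ back to $\eta^l$, for some $l>0$. This is a section of $\mathcal E(lm)$, which we may take to be smooth. ∎

## 4. Mapping tori

Fix $k\ge1$ and write $\tau=\tau_{2k}$. The class $\tau(E)\in H^{4k}(B;\mathbb R)$ is defined for smooth bundles $E\to B$ with compact oriented fibers on whose rational homology $\pi_1B$ acts unipotently. It is natural in $B$, and has the following properties [19].

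**I.** If $E_1$ and $E_2$ meet along a codimension zero part of their vertical boundaries, then $\tau(E_1\cup E_2)=\tau(E_1)+\tau(E_2)-\tau(E_1\cap E_2)$.

**II.** Let $E'\to E$ be the disk or sphere bundle of an oriented vector bundle with vanishing real Pontryagin classes. Then $\tau(E')$ is $\tau(E)$ times the Euler characteristic of that disk or sphere.

**III.** For a complex line bundle $\lambda$, $\ \tau(S(\lambda))=(-1)^{k+1}\zeta(2k+1)\,c_1(\lambda)^{2k}/(2k)!$.

**IV.** For closed fibers of even dimension, $\tau(E)$ is a multiple of the transfer of the degree $4k$ Pontryagin character of the vertical tangent bundle.

In particular, for oriented $M$, $\tau$ defines homomorphisms $\pi_{4k}\mathcal H(M)\to\mathbb R$ which commute with stabilization.

Let $\lambda$ be a complex line bundle over $\mathbb CP^n$. Let $Y$ be a compact oriented manifold with an orientation preserving action of $\mu_6$, and put
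$$\langle Y\rangle=S(\lambda)\times_{\mu_6}Y.$$
This is a bundle over $\mathbb CP^n$ whose fiber is the mapping torus of a generator $t$ of $\mu_6$. For an equivariant cell structure on $Y$, let
$$e(Y)=\sum_\kappa(-1)^{\dim\kappa}\,|\mathrm{Stab}(\kappa)|^{2k},$$
the sum taken over the orbits of cells. This number is a linear combination of the Euler characteristics of the fixed sets $Y^H$. So it is additive and invariant under equivariant homotopy equivalence.

**(4.1) Lemma.** $\ \tau\langle Y\rangle=e(Y)\,\tau(S(\lambda))$.

*Proof.* Suppose first that $Y=\mu_6\times_HD(U)$ for a representation $U$ of $H$. Then $\langle Y\rangle$ is the disk bundle of a flat orthogonal bundle over $S(\lambda^{|H|})$, and the formula follows from II and III.

In general, an invariant Morse function [32] builds $Y$ from handles of this form. The attaching regions are compact oriented $\mu_6$-manifolds of lower dimension. The result follows from I by induction on the dimension and the number of handles. ∎

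Let $F$ be the intersection of $\{x^2+y^3+z^2=1\}\subset\mathbb C^3$ with a large ball, with the action
$$w\cdot(x,y,z)=(w^3x,w^2y,z),\qquad w\in\mu_6.$$
The fixed point $(0,0,1)$ has an invariant neighborhood $D(\rho)$. The manifold $F$ is the Milnor fiber of type $A_2$. It is obtained from a $4$-disk by attaching two $2$-handles, and its boundary is connected. By [24, §9], the characteristic polynomial of $t$ on $H_2(F;\mathbb Z)$ is
$$\Delta(t)=t^2-t+1=\frac{(t^6-1)(t-1)}{(t^2-1)(t^3-1)}. \tag{4.2}$$
Since $\Delta(1)=1$, the endomorphism $1-t$ of $H_2(F;\mathbb Z)$ is invertible.

The fixed sets of $\mu_1,\mu_2,\mu_3,\mu_6$ are $F$, a punctured torus, an annulus, and two points. Their Euler characteristics are $3,-1,0,2$. It follows that
$$e(F)=2\cdot6^{2k}-3^{2k}-2^{2k}+1. \tag{4.3}$$

## 5. Proof of theorem (1.3)

Let $Y$ be the double of $F$, and let $Y_0$ be the complement in $Y$ of the interior of one copy of $D(\rho)$. Both are simply connected. The exact sequence
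$$0\longrightarrow H_2(F)\longrightarrow H_2(Y)\longrightarrow H_2(F,\partial F)\cong H^2(F)\longrightarrow0$$
shows that $1-t$ is invertible on $\widetilde H_*(Y_0;\mathbb Z)=H_2(Y;\mathbb Z)$.

All fixed sets in $\partial F$ and in $S(\rho)$ are closed manifolds of odd dimension, so $e(\partial F)=e(S(\rho))=0$. By (4.3),
$$e(Y_0)-e(D(\rho))=2e(F)-2\cdot6^{2k}=2(2^{2k}-1)(3^{2k}-1).$$

Take $n\ge2k$ and $\lambda=\eta^m$, with $m$ sufficiently divisible. By (2.3)(ii) we have $\langle D(\rho)\rangle\cong S(\eta^{6m})\times D^4$. By (1.5) this bundle embeds fiberwise in the interior of $\mathbb CP^n\times D^5$. Define
$$E=\big(\mathbb CP^n\times D^5-\operatorname{int}\langle D(\rho)\rangle\big)\ \cup_{\langle S(\rho)\rangle}\ \langle Y_0\rangle. \tag{5.1}$$
Applying I to $E$ and to the trivial bundle, and then using (4.1) and III, we find
$$\tau(E)=\tau\langle Y_0\rangle-\tau\langle D(\rho)\rangle=2(2^{2k}-1)(3^{2k}-1)\,\tau(S(\lambda))\ \neq\ 0. \tag{5.2}$$

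We claim that each fiber $E_b$ is a disk. The complement of a circle in $D^5$ is simply connected, and $\langle S(\rho)\rangle_b\to\langle Y_0\rangle_b$ is an isomorphism on $\pi_1$. So $E_b$ is simply connected. There is an equivariant collapse $Y_0\to D(\rho)$ which is the identity on the boundary. By the Wang sequence it induces an integral homology equivalence of mapping tori, and hence one from $E_b$ to $D^5$. Thus $E_b$ is contractible with boundary $S^4$. Capping it off gives a homotopy $5$-sphere, which is diffeomorphic to $S^5$ [23, §9]. By the disk theorem, $E_b\cong D^5$ relative to the boundary.

Therefore $\tau$ is nonzero in $H^{4k}(B\mathrm{Diff}_\partial(D^5);\mathbb R)$. This space is a connected loop space under boundary connected sum, and $\tau$ is primitive by I. By the Milnor–Moore theorem, its rational homology is generated as an algebra by spherical classes. A primitive class vanishes on decomposables, so $\tau$ is nonzero on a spherical class. This gives a bundle $E'\to S^{4k}$ as in the first assertion.

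Writing $D^5=D^4\times I$, we regard $E'$ as a bundle of $h$-cobordisms on $D^4$. Since $\tau$ commutes with stabilization and the stable group has rank one, the map in (1.3) is onto for $d\ge4$. We also see that $\tau$ detects the stable group rationally.

It remains to treat $d=3$, since the maps for smaller $d$ factor through this one. By Hatcher's theorem [17], $\mathcal C(D^3)\simeq\mathrm{Diff}_\partial(D^4)$. Take a $D^4$-bundle over $S^{4k}$ with trivialized boundary, and cap it off by a trivial disk bundle. This does not change $\tau$. The resulting $S^4$-bundle is topologically trivial by the Alexander trick, so its vertical rational Pontryagin classes vanish. By IV, $\tau=0$. ∎

*Proof of (1.4).* Suppose first that $M$ is oriented. Stabilize $E'$ to a bundle of $h$-cobordisms on $D^d$, and extend it trivially over $M$. By I and II the torsion is $\tau(E')$.

For odd $d\geq 7$, the vertical boundary of $E'\times D^{d-4}$ is an $S^d$-bundle with torsion $2\tau(E')$. It contains a trivial disk bundle, whose complement is a $D^d$-bundle with trivialized boundary and the same torsion. Insert this bundle, or $E'$ itself if $d=5$, in $S^{4k}\times M$. By I the torsion is nonzero.

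In each case the class has infinite order by naturality of $\tau$. If $M$ is not orientable, apply $\tau$ to the fiberwise orientation cover, which contains two copies of the inserted bundle. ∎

## 6. Refined torsion

From now on spectra are rationalized, and homology is rational unless otherwise indicated. We write $A_j(X)=\pi_jA(X)$. Let $\mathrm{Wh}(X)$ be the cofiber of the assembly map $X_+\wedge A(*)\to A(X)$. In view of (1.3) we may assume that the manifold $N$ of (1.2) has positive dimension.

Let $V$ be a bundle of compact smooth manifolds over a finite complex $B$. Let $\partial_0V$ be a codimension zero subbundle of its vertical boundary, and let $V\to Y$ be a map to a fibration over $B$. The retractive spaces $V_b\cup_{\partial_0V_b}Y_b$ define the *characteristic* $\chi$, a section of the bundle of spectra $A(Y_b)$.

We recall the PL form of the index theorem. In Waldhausen's model [30, 3.2.1 and 3.3.1], assembly is the map from the $K$-theory of finite retractive spaces with respect to simple maps to their $K$-theory with respect to weak equivalences. A triangulated bundle is a family with respect to simple maps [31, Chapter 1]. This gives the following.

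**(6.1)** *The image of $\chi$ in $\mathrm{Wh}(Y_b)$ has a preferred trivialization. It is natural in $Y$ and additive for sums of retractive spaces. It is preserved by excision, and by passage to a disk bundle over the pair $(V,\partial_0V)$.*

For the last two properties, note that excision does not change the retractive space, and that the projection of a disk bundle is a simple map.

If the retractive spaces are stably contractible, then $\chi$ itself has a second trivialization. For bundles of $h$-cobordisms, the two together define
$$\mathcal T^{PL}:\mathcal H(N\times I^r)\longrightarrow\Omega^{\infty+1}\mathrm{Wh}(N). \tag{6.2}$$
By (6.1), this map commutes with stabilization, and for $r\geq1$ it is an $H$-map with respect to juxtaposition.

**(6.3) Definition.** A *model of size $r$* over $B$ consists of a pair $(V,\partial_0V)$ with fibers of dimension $r+1$, a bundle $P$ of circles or $2$-tori, and a fiberwise map $\pi:V\to P$ which makes $\partial_0V$ a disk bundle over $P$. We require:

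(6.3.1) $H_*(V_b,\partial_0V_b;\mathbb Z)=0$.

(6.3.2) $\pi_1(\partial_0V_b)$ normally generates $\pi_1(V_b)$.

(6.3.3) $V_b$ is built on $\partial_0V_b$ by handles of index at most $r-2$.

An *Euler structure* is a trivialization $v$ of the section $\chi$ of $A(P_b)$.

Let $f:P\to X$ be a map which is trivial on the fundamental group of each fiber. By (6.3.1), the retractive spaces become stably contractible over $X$. This trivialization and $f_*v$ form a loop in $A(X)$ for each point of $B$. We obtain the *refined torsion*
$$\mathcal T(v,f):H_j(B)\longrightarrow A_{j+1}(X).$$

Say that an element of $A_{j+1}(N)$, $j\geq1$, is *$r$-realizable* if its image in $\pi_{j+1}\mathrm{Wh}(N)$ lies in $\mathcal T^{PL}(\pi_j\mathcal H(N\times I^r)\otimes\mathbb Q)$. These elements form a subspace, which increases with $r$.

**(6.4) Lemma.** *Suppose that, for a model of size $r$, the bundle $\partial_0V$ embeds fiberwise in $B\times\mathbb R^r$. Then the values of $\mathcal T(v,f)$ are $r$-realizable, for every $v$ and every $f:P\to N$.*

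*Proof.* Let $M=N\times I^r$, and let $\iota:\partial_0V\to\operatorname{int}I^r$ be an embedding on each fiber. We may assume that $f\pi$ is fiberwise smooth, with values in the interior of $N$. Put $\xi=(f\pi)^*TN$. For small $\epsilon$, the map
$$(p,z)\longmapsto\big(\exp_{f\pi(p)}(\epsilon z),\ \iota(p)\big)$$
embeds $D(\xi)|\partial_0V$ fiberwise in $B\times M$, in codimension zero. Use it to attach $D(\xi)$ to the top of $B\times M\times I$, and call the result $W$.

By (6.3.1) and (6.3.2), $W_b$ is simply connected and $H_*(W_b,M;\mathbb Z)=0$. By (6.3.3), $W_b$ is built on its upper boundary by handles of index at least three. So the upper boundary is also simply connected. Thus $W_b$ is an $h$-cobordism, and it is trivial by Smale's theorem.

By (6.1), the preferred trivialization for $(W,B\times M)$ is the image under $f$ of the one for $(V,\partial_0V)$ in $\mathrm{Wh}(P_b)$. The Euler structure gives another trivialization in $\mathrm{Wh}(P_b)$. Now $A(P_b)$ is rationally the $K$-theory of a Laurent polynomial ring over $\mathbb Z$. By the fundamental theorem for regular rings, assembly is an equivalence for $P_b$, so $\mathrm{Wh}(P_b)$ is contractible. The two trivializations are therefore homotopic, and $\mathcal T^{PL}(W)$ is the image of $\mathcal T(v,f)$.

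Finally, by the Milnor–Moore theorem, a class in $H_j(\mathcal H(M))$ is spherical modulo decomposables. The $H$-map $\mathcal T^{PL}$ evaluates to zero on decomposables. ∎

## 7. Three models

Let $LX$ be the free loop space of a connected space $X$, and $L_0X$ the component of the constant loops. We write $H^{\mathbb T}_*$ for the homology of the homotopy orbits under rotation.

*Size four.* To $S^1\times D^3\times I$ attach an orientable $1$-handle, so that the fundamental group is free on $t$ and $a$. Then attach a $2$-handle along $tat^{-1}a^{-2}$. Let $\pi$ be the retraction to $S^1$ which kills $a$. The relative chain complex over $\mathbb Z[t^{\pm1}]$ is multiplication by $t-2$, so this is a model of size four over a point. Its relative Euler characteristic is zero, so it has an Euler structure. Taking constant families over finite complexes mapping to $LN$, we obtain
$$\mathcal T_4:H_j(LN)\longrightarrow A_{j+1}(N). \tag{7.1}$$

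*Size five.* Consider the $\mathbb T$-manifolds
$$\mathbb T\times_{\mu_6}(F\times I)\ \supset\ \mathbb T\times_{\mu_6}(D(\rho)\times0),$$
with their projection to the circle $\mathbb T/\mu_6$. Condition (6.3.1) follows from (4.2) and the Wang sequence, and (6.3.2) holds since $F$ is simply connected. The handles have index at most three. So every principal $\mathbb T$-bundle has an associated model of size five.

The action has no fixed points, and accordingly there is a universal Euler structure. To see this directly, use assembly to write
$$A(\mathbb T/\mu_6)^{h\mathbb T}\simeq\big((\mathbb T/\mu_6)_+\wedge A(*)\big)^{h\mathbb T}\simeq\Sigma A(*).$$
This spectrum has $\pi_0=0$, so the equivariant characteristic has a trivialization. Fix one. Since a finite cover of the acting circle does not affect rational equivariant homology, we obtain maps
$$\mathcal T_5:H_j^{\mathbb T}(L_0X)\longrightarrow A_{j+1}(X), \tag{7.2}$$
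natural in $X$.

*Size six.* Let $q:E\to X$ be a principal circle bundle and $\varepsilon:E\to N$ a map. Pullback of retractive spaces defines the transfer $q^!:A(X)\to A(E)$. Given one of the models of size five and $f:P\to X$, put
$$\widetilde P=f^*E,\qquad \widetilde V=(f\pi)^*E.$$
The pair $(\widetilde V_b,\partial_0\widetilde V_b)$ is acyclic by the Gysin sequence. It fibers over a $2$-torus with fiber $(F\times I,D(\rho))$, so it satisfies (6.3.2) and has handles of index at most four. This is a model of size six.

Its characteristic is the transfer of that of $V$, and we give it the transferred Euler structure. Pullback commutes with pushforward in the cartesian square defining $\widetilde P$. Hence the refined torsion for $\widetilde P\to E\to N$ is
$$\mathcal T_6=\varepsilon_*\,q^!\,\mathcal T_5:H_j^{\mathbb T}(L_0X)\longrightarrow A_{j+1}(N). \tag{7.3}$$

**(7.4) Lemma.** *For $r=4,5,6$ the values of $\mathcal T_r$ are $r$-realizable, where $X=N$ in the case $r=5$.*

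*Proof.* We check the hypothesis of (6.4). For $r=4$ it is clear.

Let $n>j$. The map $\mathbb CP^n\to B\mathbb T$ classifying $\eta^m$ is a $(2n+1)$-connected map followed by a map with fiber $B\mu_m$. So every class in $H_j^{\mathbb T}(L_0X)$ is carried by a finite complex $B$ over which the principal $\mathbb T$-bundle is pulled back from $S(\eta^m)$. For sufficiently divisible $m$, (2.3)(ii) and (1.5) give
$$\partial_0V\cong P\times D^4,\qquad P\times D^3\subset B\times\mathbb R^4.$$
This settles $r=5$.

For $r=6$, first replace $X$ by the homotopy pullback $X'$ of the classifying maps of $q$ and $\eta^m$. The map $X'\to X$ factors in the same way. So $L_0X'\to L_0X$ is a $2n$-connected map followed by a map whose fiber is a finite union of copies of $B\mu_m$. It is therefore onto on $H_j^{\mathbb T}$.

By naturality we may thus assume that $\widetilde P\to P$ is also pulled back from $S(\eta^m)$. Then $\widetilde P\times D^3$ embeds in $P\times\mathbb R^4$ over $P$, and
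$$\partial_0\widetilde V\cong\widetilde P\times D^4\ \subset\ P\times\mathbb R^5\ \subset\ B\times\mathbb R^6.\qquad∎$$

## 8. The trace

Write $\mathbb Q[X]$ for the rational chains on $X$. Let $\mathcal P(X)$ be the $\infty$-category of compact local systems of rational chain complexes on $X$. Its Hochschild homology is $\mathbb Q[LX]$, naturally in $X$ and compatibly with products and the circle action [8, 13]. Put
$$HC^-_*(X)=\pi_*\,\mathbb Q[LX]^{h\mathbb T}.$$
This is a module over $\mathbb Q[u]$, where $u$ has degree $-2$. It receives the trace $\mathrm{tr}:A_*(X)\to HC^-_*(X)$, which commutes with pushforward and transfer because it is natural for exact functors.

We have the projection, the norm, and the forgetful map
$$H_j(LX)\xrightarrow{\ p\ }H_j^{\mathbb T}(LX)\xrightarrow{\ \nu\ }HC^-_{j+1}(X)\xrightarrow{\ h\ }H_{j+1}(LX).$$
The composite $\partial=h\nu$ is the Gysin map, and $\ker h=u\,HC^-_*(X)$. If $c$ denotes cap product with the Euler class, then $\nu c=u\nu$ and $\ker c=\operatorname{im}p$.

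We use two theorems of Goodwillie and one of Vigué-Poirrier.

**(8.1)** *If $Y\to Y'$ is $2$-connected and $\mathcal M$ is the fiber of $\mathbb Q[LY]\to\mathbb Q[LY']$, the Tate construction of $\mathcal M$ vanishes. Equivalently, the norm $\Sigma\mathcal M_{h\mathbb T}\to\mathcal M^{h\mathbb T}$ is an equivalence* [13].

**(8.2)** *For simply connected $Y$, the trace is an isomorphism $A_*(Y)/A_*(*)\to HC_*^-(Y)/HC_*^-(*)$* [14].

**(8.3)** *For a formal simply connected $Y$ of finite type, $c$ vanishes on $H_*^{\mathbb T}(LY)/H_*^{\mathbb T}(*)$* [29].

We turn to the traces of $\mathcal T_4$ and $\mathcal T_5$. Let $R=\mathbb Q[t^{\pm1}]$, let $R'$ be its localization at the ideal $(t-1)$, and let $\delta=t\,d/dt$. Then $\mathcal P(S^1)$ is the category of perfect $R$-modules. Its Verdier quotient by the modules supported away from $t=1$ is the category of perfect $R'$-modules.

For $\gamma\in L_0X$, the functor $\gamma_!:\mathcal P(S^1)\to\mathcal P(X)$ kills the modules supported away from $t=1$. So it factors through the quotient, naturally in $\gamma$. This gives a pairing
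$$HH(R')\otimes\mathbb Q[L_0X]\longrightarrow\mathbb Q[LX]. \tag{8.4}$$
Two circles act here. The pairing is equivariant for the action of $\mathbb T$ on the Hochschild complexes $HH(R')$ and $\mathbb Q[LX]$. It is invariant for the group $\mathbb T'$ of rotations of $S^1$, which acts on both factors of the source.

The homotopy groups of $HH(R')$ are $R'$ in degree zero and $R'\,dt/t$ in degree one. Pairing with $g\in R'$ defines
$$\Psi_g:H_j(L_0X)\longrightarrow H_j(LX).$$
For $g=t^m$ this is induced by the map $\psi^m(\gamma)(z)=\gamma(z^m)$.

**(8.5) Lemma.** *There is a decomposition $H_j(L_0X)=\bigoplus_{w=0}^jH_j^{(w)}$ such that $\Psi_g$ acts on $H_j^{(w)}$ as the scalar $(\delta^wg)(1)$. The image of $\partial$ on $H_*^{\mathbb T}(L_0X)$ is a sum of subspaces of pure weight $w$, and $\partial p$ lowers the weight by one.*

This is the Hodge decomposition of [7]. We include a proof, since we need the formula for rational functions $g$.

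*Proof.* Let $B\to L_0X$ be a map from a complex of dimension $j$. Over $B$, the map $\Psi_g$ is the trace of the endomorphism $g$ of the family $\gamma_!R'$. The endomorphism $t-1$ is null at each point of $B$. By multiplicativity of the skeletal filtration, $(t-1)^{j+1}$ is null over $B$. So $\Psi_g$ vanishes on $H_j$ for $g\in(t-1)^{j+1}R'$, and there are operators $e_w$ with
$$\Psi_g=\sum_{w=0}^j(\delta^wg)(1)\,e_w,\qquad\text{in particular}\qquad\psi^m=\sum_{w=0}^jm^we_w.$$
The identities $\psi^m\psi^l=\psi^{ml}$ and $\psi^1=1$ show that the $e_w$ are orthogonal idempotents with sum one.

For $a\in\mathbb T$ we have $\psi^m(a^m\cdot\gamma)=a\cdot\psi^m(\gamma)$. Hence, for $m>0$, the map $\psi^m$ preserves the image of $\partial$, and $m\,\psi^m\,\partial p=\partial p\,\psi^m$. The remaining assertions follow. ∎

Since $HH(R')$ has no homotopy above degree one, $g\,dt/t$ lifts uniquely to a class
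$$\theta_g\in\pi_1\,HH(R')^{h(\mathbb T\times\mathbb T')}.$$
Pairing with $\theta_g$ by (8.4) defines
$$\Phi_g:H_j^{\mathbb T}(L_0X)\longrightarrow HC^-_{j+1}(X).$$

**(8.6) Theorem.** *Let $x\in H_*^{\mathbb T}(L_0X)$, and suppose that $\partial x$ has weight $w$. Then for $i\ge0$,*
$$\Phi_g(c^ix)\ \equiv\ \pm(\delta^{w+i}g)(1)\,u^i\nu(x)\pmod{u^{i+1}HC^-_*(X)}.$$

*Proof.* The degree one operator of $\mathbb T$ on $HH_*(R')$ is the de Rham differential $g\mapsto(\delta g)\,dt/t$. The group $\mathbb T'$ acts on perfect modules by tensoring with a loop of invertible modules with monodromy $t^{\pm1}$. So its degree one operator is $g\mapsto\pm g\,dt/t$.

In the homotopy fixed point spectral sequence, the differential of $g$ therefore gives the relation $c\,\theta_g=\pm u\,\theta_{\delta g}$, where $c$ is the Euler class of $\mathbb T'$. It follows that
$$\Phi_g(cx)=\pm u\,\Phi_{\delta g}(x). \tag{8.7}$$

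Now forget the action of $\mathbb T$. By the same formula for $\mathbb T'$, the class $\pm\theta_g$ becomes the $\mathbb T'$-transfer of $g$. The projection formula gives
$$h\Phi_g(x)=\pm\Psi_g(\partial x)=\pm(\delta^wg)(1)\,h\nu(x).$$
This is the case $i=0$. The general case follows by applying (8.7) $i$ times. ∎

**(8.8) Theorem.** *The Euler structure of the model of size four may be chosen so that*
$$\mathrm{tr}\,\mathcal T_4=\Phi_{g_4}\,p,\qquad \mathrm{tr}\,\mathcal T_5=\Phi_{g_5},$$
*where $(\delta^wg_4)(1)\neq0$ for all $w\geq0$, and $(\delta^wg_5)(1)\neq0$ for all odd $w$.*

*Proof.* Up to a shift, the relative chain complexes of the two models over $R$ are $R/(2-t)$ and $R/\Delta$. They vanish over $R'$. So each Euler structure gives a loop in $K(R')$, and the linearized refined torsion is the image of this loop under the functors $\gamma_!$. For size five the loop is invariant under rotation.

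By the localization sequence, the two loops are $\pm[2-t]$ and $\pm[\Delta]$ modulo $K_1(R)\otimes\mathbb Q$. The trace on $K_1$ is $d\log$, and it takes $K_1(R)\otimes\mathbb Q$ to constant multiples of $dt/t$. By uniqueness of the lifts $\theta_g$, the stated formulas hold with
$$g_4=\pm\delta\log(2-t)+\text{constant},\qquad g_5=\pm\delta\log\Delta+\text{constant}.$$

Changing the first Euler structure by a multiple of $[t]\in A_1(S^1)$, we arrange that $g_4(1)\neq0$. For $w\ge1$,
$$(\delta^wg_4)(1)=\pm\sum_{m\ge1}m^w2^{-m}\neq0.$$

Let $b_l$ be the Bernoulli numbers. Putting $t=e^x$ in (4.2), and using
$$\log\frac{e^x-1}{x}=\frac x2+\sum_{l\ge2}\frac{b_l}{l}\,\frac{x^l}{l!},$$
we find for $w\ge1$ that
$$(\delta^wg_5)(1)=\pm(2^{w+1}-1)(3^{w+1}-1)\,\frac{b_{w+1}}{w+1}.$$
This is nonzero when $w$ is odd. ∎

## 9. Transfer

We now choose the circle bundle in (7.3). The free loop transfer of circle bundles has been studied by Lind and Malkiewich [21] and by Naef and Stoll [25]. What we need is a surjectivity statement for a universal example.

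Let $\mathbb U$ be another copy of the circle group, and put
$$E=\mathrm{Map}(\mathbb U,N),\qquad X=E_{h\mathbb U}.$$
Up to homotopy, the projection $q:E\to X$ is a principal $\mathbb U$-bundle. Let $\varepsilon:E\to N$ be evaluation at $1$. On Hochschild homology, pullback along $q$ followed by pushforward along $\varepsilon$ gives a $\mathbb T$-equivariant map
$$\Theta=\varepsilon_*q^!:\mathbb Q[LX]\longrightarrow\mathbb Q[LN].$$
We have $\mathrm{tr}\,\mathcal T_6=\Theta\,\mathrm{tr}\,\mathcal T_5$.

**(9.1) Theorem.**

(i) *The map $\Theta:H_*(L_0X)\to H_*(LN)$ takes even weights to odd weights, and odd weights to even weights.*

(ii) $\ H_*^{\mathbb T}(LN)=\Theta H_*^{\mathbb T}(L_0X)+pH_*(LN)+H_*^{\mathbb T}(*)$.

*Proof.* Let $T=\mathbb T\times\mathbb U$, and let $Z=L_0E$ be the space of null-homotopic maps $T\to N$. The group $G=L\mathbb U\rtimes\mathbb T$ acts on $Z$. Since $\mathbb U$ has fixed points in $E$, we have $\pi_1E=\pi_1X$, and so
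$$L_0X=Z_{hL\mathbb U},\qquad (L_0X)_{h\mathbb T}=Z_{hG}.$$
Let $\alpha$ and $\beta$ be the automorphisms of $T$ given by
$$\alpha(z_1,z_2)=(z_1,z_1z_2),\qquad\beta(z_1,z_2)=(z_1z_2,z_2).$$
Then $L\mathbb U\simeq\mathbb U\times\mathbb Z$, and $G$ is equivalent to its subgroup $T\rtimes\langle\alpha\rangle$.

*Description of $q^!$.* Under convolution, $\mathcal P(\mathbb U)$ acts on $\mathcal P(E)$, and $\mathcal P(X)=\mathcal P(E)\otimes_{\mathcal P(\mathbb U)}\mathcal P(*)$. Pullback along $q$ is obtained by base change from pullback along $\mathbb U\to*$. Put $\Lambda=\mathbb Q[L\mathbb U]=HH(R)$. Since $\mathbb Q[LX]=\mathbb Q[LE]\otimes_\Lambda\mathbb Q$, we obtain
$$q^!=1\otimes\kappa,\qquad\kappa:\mathbb Q\longrightarrow\Lambda.$$
Here $\kappa$ is the $\mathbb T$-equivariant $\Lambda$-module map induced by the functor $\mathbb Q\mapsto R/(t-1)$. Equivalently, it is a $G$-map $\mathbb Q\to\mathbb Q[G/\mathbb T]$.

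The complex $\mathrm{Hom}_\Lambda(\mathbb Q,\Lambda)=\mathbb Q[\mathbb U\times\mathbb Z]^{h(\mathbb U\times\mathbb Z)}$ has a single homotopy group, in degree zero:
$$H_1(\mathbb U)\otimes H^1(\mathbb Z;\mathbb Q[\mathbb Z])\cong\mathbb Q. \tag{9.2}$$
Hence the homotopy classes of $G$-maps $\mathbb Q\to\mathbb Q[G/\mathbb T]$ also form a line.

We claim that $\kappa$ spans this line. Let $\Lambda_0$ be the fiber of $HH(R)\to HH(R[(t-1)^{-1}])$. There are no nonzero $\Lambda$-module maps of any degree from $\mathbb Q$ to the localized term, so $\kappa$ lifts uniquely to $\Lambda_0$. The lift takes $1$ to the class of $R/(t-1)$. Up to sign this class is the boundary of $d\log(t-1)$, which is nonzero because the form has a pole. This proves the claim.

Reversal of loops fixes $\mathbb U\subset L\mathbb U$ and inverts $\mathbb Z$, so it acts on (9.2) by $-1$. Therefore $\Theta\psi^{-1}=-\psi^{-1}\Theta$ on homology. Since $\psi^{-1}=(-1)^w$ in weight $w$, this proves (i).

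*The image of $q^!$.* The exact sequence $0\to\mathbb Q[\mathbb Z]\to\mathbb Q[\mathbb Z]\to\mathbb Q\to0$ and the Gysin map of the circle bundle $G/\mathbb T\to G/T$ give $G$-maps
$$\mathbb Q\longrightarrow\Sigma\,\mathbb Q[G/T]\longrightarrow\mathbb Q[G/\mathbb T].$$
Their composite is a multiple of $\kappa$. Thus the composite of the Wang and Gysin maps
$$H_j(Z_{hG})\longrightarrow H_{j-1}(Z_{hT})\longrightarrow H_j(Z_{h\mathbb T})$$
is a multiple of $q^!$. Put $H=H_{j-1}(Z_{hT})$, and let
$$\ell:H\longrightarrow H_j^{\mathbb T}(LN)$$
be the Gysin map followed by restriction to $\mathbb T\times1$. The image of the Wang map is $\ker(\alpha-1)$. So the image of $\Theta$ contains $\ell(\ker(\alpha-1))$.

The automorphism $\beta$ is the identity on $\mathbb T\times1$ and on the quotient of $T$ by this subgroup. Hence $\ell\beta=\ell$.

Moreover, the action of $SL_2(\mathbb Z)$ on $H$ extends to $GL_2(\mathbb Q)$. For a finite covering homomorphism $a:T\to T$, let $Z^a$ denote $Z$ with $T$ acting through $a$. We have maps
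$$Z_{hT}\longleftarrow(Z^a)_{hT}\longrightarrow Z_{hT}.$$
The first has fiber $B(\ker a)$. The second is induced by precomposition with $a$, which is a rational equivalence of the nilpotent space $Z$. So both are rational homology equivalences. The resulting automorphisms of $H$ are compatible with composition, and inverting scalar matrices gives the extension.

The space $H$ is finite dimensional. By the lemma in the Appendix,
$$H=\ker(\alpha-1)+\operatorname{im}(\beta-1).$$
Consequently the image of $\Theta$ contains all of $\ell(H)$.

*The image of $\ell$.* Put $Y=LN$ and $\Pi=\pi_1Y=\pi_2N$. The Postnikov map $Y\to B\Pi$ is $\mathbb T$-equivariant by functoriality. Regard $Z$ as the space of null-homotopic maps $\mathbb U\to Y$. The corresponding space for $B\Pi$ is equivalent to $B\Pi$. Let
$$\mathcal M=\mathrm{fiber}\big(\mathbb Q[Z]\to\mathbb Q[B\Pi]\big),\qquad\mathcal N=\mathrm{fiber}\big(\mathbb Q[Y]\to\mathbb Q[B\Pi]\big).$$
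By (8.1), restricted to the null component, $\Sigma\mathcal M_{h\mathbb U}\simeq\mathcal M^{h\mathbb U}$. The maps which are constant on $\mathbb U$ give a $\mathbb T$-equivariant section of
$$\Sigma\mathcal M_{h\mathbb U}\simeq\mathcal M^{h\mathbb U}\longrightarrow\mathcal M\longrightarrow\mathcal N,$$
where the last map is evaluation at $1$. Taking $\mathbb T$-orbits, we see that $\ell(H)$ contains the kernel of $H_j^{\mathbb T}(Y)\to H_j^{\mathbb T}(B\Pi)$.

Finally, $Y\to B\Pi$ factors equivariantly through $LK(\Pi,2)$, and $K(\Pi,2)$ is formal. By (8.3), the image of $H_*^{\mathbb T}(Y)$ in $H_*^{\mathbb T}(B\Pi)$ lies in $pH_*(B\Pi)+H_*^{\mathbb T}(*)$. The map $H_*(Y)\to H_*(B\Pi)$ is onto, as one sees from Pontryagin products of one dimensional classes in $\Omega N$. So every class in $H_*^{\mathbb T}(Y)$ differs from an element of the kernel by an element of $pH_*(Y)+H_*^{\mathbb T}(*)$. This proves (ii). ∎

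## 10. Proof of theorem (1.2)

Let $\mathcal A=HC_*^-(N)/HC_*^-(*)$. By (8.1), the norm identifies $\mathcal A$ with a shift of $H_*^{\mathbb T}(LN)/H_*^{\mathbb T}(*)$. So $\mathcal A$ is finite dimensional in each degree, and vanishes in degrees below two.

The inverse limit of $\mathcal A$ under $u$ is the reduced Tate homology, which is zero by (8.1). It follows that in any given degree, $u^i\mathcal A$ vanishes for large $i$.

Let $\mathcal R\subset\mathcal A$ be spanned by the traces of the values of $\mathcal T_4$, of $\mathcal T_5$ for the space $N$, and of $\mathcal T_6$ for the bundle of section 9. To show that $\mathcal R=\mathcal A$, it suffices to prove
$$u^i\mathcal A\ \subset\ \mathcal R+u^{i+1}\mathcal A,\qquad i\ge0. \tag{10.1}$$

By (9.1)(ii) and (8.5), $\mathcal A$ is spanned by classes $\nu p(z)$ and $\Theta\nu(x)$, where $z\in H_*(LN)$ has pure weight, and $x\in H_*^{\mathbb T}(L_0X)$ is such that $\partial x$ has pure weight $w$. Here zero is regarded as having every weight. There are three cases.

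(a) *The class $\nu p(z)$.* It is killed by $u$, so only $i=0$ matters. Since $\partial p(z)$ has pure weight, (8.6) and (8.8) show that $\mathrm{tr}\,\mathcal T_4(z)$ is a nonzero multiple of $\nu p(z)$ modulo $u\mathcal A$.

(b) *The class $\Theta\nu(x)$, with $w+i$ odd.* Apply (8.6) and (8.8) in $X$, and then the $\mathbb Q[u]$-linear map $\Theta$. We find that $\mathrm{tr}\,\mathcal T_6(c^ix)$ is a nonzero multiple of $u^i\Theta\nu(x)$ modulo $u^{i+1}\mathcal A$.

(c) *The class $\Theta\nu(x)=\nu(\Theta x)$, with $w+i$ even.* By (9.1)(i) and (8.5), $\Theta x$ is a sum of classes $y$ such that $\partial y$ has a pure weight $w'$ with $w'+i$ odd. By (8.6) and (8.8), applied in $N$, the class $\mathrm{tr}\,\mathcal T_5(c^iy)$ is a nonzero multiple of $u^i\nu(y)$ modulo $u^{i+1}\mathcal A$.

This proves (10.1). The summand $A_*(*)$ maps to zero in $\pi_*\mathrm{Wh}(N)$. So by (8.2) and (7.4), every element of $A_{j+1}(N)$ is $6$-realizable. If $N$ is formal, (8.3) shows that $u\mathcal A=0$ and that the classes in (a) span $\mathcal A$. In that case every element is $4$-realizable. Let $r=6$ or $4$ accordingly.

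It remains to count dimensions. The kernel of $A_{j+1}(N)\to\pi_{j+1}\mathrm{Wh}(N)$ is the image under assembly of the groups $H_a(N)\otimes A_b(*)$ with $a+b=j+1$. For $a,b>0$ this image is zero. Indeed, it maps to zero in $A_*(*)$, and it has zero trace because $HC^-_b(*)=0$, so (8.2) applies.

Let $J$ be the image of $\pi_j\mathcal H(N\times I^r)\otimes\mathbb Q$ in the stable group. By what we have shown, and by (1.1),
$$\dim\mathcal T^{PL}(J)\ \ge\ \dim\frac{A_{j+1}(N)}{H_{j+1}(N)\oplus A_{j+1}(*)}\ =\ \dim\big(\pi_j\mathcal H^s(N)\otimes\mathbb Q\big)-\dim A_{j+1}(*).$$

If $j$ is not divisible by four, then $A_{j+1}(*)=0$ and we are done. If $j=4k$, this group has dimension one. The bundle $E'$ of section 5, stabilized and inserted over a disk in $N\times I^r$, gives an element of $J$. It is nonzero because $\tau_{2k}(E')\neq0$. It lies in the kernel of $\mathcal T^{PL}$ by (6.1), since $\mathrm{Wh}(*)$ is contractible. So $J$ is the whole stable group. ∎

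## Appendix

Let $\alpha(x)$ and $\beta(x)$, $x\in\mathbb Q$, be the two opposite families of elementary matrices in $SL_2(\mathbb Q)$. Write $\alpha=\alpha(1)$ and $\beta=\beta(1)$. The first part of the following is classical; compare [26].

**Lemma.** *Any action of the abstract group $SL_2(\mathbb Q)$ on a finite dimensional rational vector space $H$ is algebraic, and $H=\ker(\alpha-1)+\operatorname{im}(\beta-1)$.*

*Proof.* The element $\alpha(x)$ is conjugate to $\alpha(x)^4$, so its eigenvalues on $H$ are permuted by the fourth power map. They are therefore $l$-th roots of unity, for an $l$ depending only on $\dim H$. Since $\alpha(x)=\alpha(x/l)^l$, it acts unipotently. Hence it acts by $\exp(x\log\alpha)$, a polynomial in $x$. The same holds for $\beta(x)$.

On a nonempty Zariski open subset of $SL_2$, a matrix has the form $\alpha(x)\beta(y)\alpha(z)$ with $x,y,z$ regular functions. The action is thus regular on this set and on its translates, so it is algebraic.

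It follows that $H$ is a sum of symmetric powers of the standard representation. In each of these, $\ker(\alpha-1)$ is an extreme weight space, and $\operatorname{im}(\beta-1)$ is the sum of the other weight spaces. ∎
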